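\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist{itemsep=0pt}

\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\bin}{\{0,1\}}
\newcommand{\PL}{\textsf{PairLin}}
\newcommand{\loc}{\mathsf{loc}}
\newcommand{\glob}{\mathsf{glob}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}

\title{Almost Polynomial Hardness of Coloring 2-Colorable Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

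\begin{abstract}
All known efficient algorithms for coloring a 2-colorable $q$-uniform hypergraph on $N$ vertices, with $q\ge3$, use $N^{\Omega(1)}$ colors. The strongest hardness result that we know of, due to Huang and building on Khot and Saket, excludes $2^{(\log N)^{1/10-o(1)}}$ colors.

We raise the exponent from $1/10$ to $1-\eps$. For every $\eps>0$ and $q\ge9$, it is quasi-NP-hard to color a 2-colorable $q$-uniform hypergraph with $2^{(\log N)^{1-\eps}}$ colors, or even to find an independent set of the corresponding density. If 3SAT requires time $2^{n^{\Omega(1)}}$, the bound becomes $N^{1/(\log\log N)^{O(1)}}$. The same bounds hold for 4-colorable 6-uniform hypergraphs.

The proof resembles in outline the vector-valued PCP method of Guruswami, Lin, Ren, Sun, and Wu from parameterized complexity. We reduce 3SAT to a system of pairs of vector-valued linear equations, in which one equation of each pair must hold. A single Reed-Muller test then checks all coordinates of an equation together. The reduction is deterministic and uses neither the PCP theorem nor parallel repetition.
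\end{abstract}

\tableofcontents

\section{Introduction}

For many optimization problems, the theory of PCPs has produced hardness results close to the guarantees of the best algorithms. Coloring with a promise is a notable exception. Here the input is known to be colorable with very few colors, and we ask how many colors an efficient algorithm needs.

A basic case is \emph{hypergraph coloring}. We are given a $q$-uniform hypergraph on $N$ vertices, with $q\ge3$ fixed. Its vertices can be colored with two colors so that no edge is monochromatic. Polynomial-time algorithms find a proper coloring with $\tilde O(N^{1-1/q})$ colors \cite{AKMR96,CF96}, and no algorithm using $N^{o(1)}$ colors is known for any $q\ge3$.

How close to a polynomial can the lower bound get? A constant number of colors was ruled out by Guruswami, H{\aa}stad, and Sudan \cite{GHS02} for $q=4$, and by Dinur, Regev, and Smyth \cite{DRS05} for $q=3$. Polylogarithmic bounds followed \cite{DG15,Sak14,Bha18}. The low-degree long code gave quasi-NP-hardness for $2^{2^{\Omega(\sqrt{\log\log N})}}$ colors \cite{GHHSV17}. Khot and Saket \cite{KS17} reached $2^{(\log N)^{\Omega(1)}}$ colors for $q=12$, and Varma \cite{Var15} lowered the uniformity to $8$. Huang \cite{Hua15} obtained $2^{(\log N)^{1/10-o(1)}}$, again for $q=8$. To our knowledge this is the best bound for any constant $q$.

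More is known under a weaker promise. If the hypergraph is only \emph{almost} 2-colorable, it is quasi-NP-hard to find an independent set of density $2^{-(\log N)^{1-\eps}}$ \cite{KS14}. We prove this bound for hypergraphs that are exactly 2-colorable.

\begin{theorem}\label{thm:quasi}
Fix $\eps>0$ and $q\ge9$. Unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$, no polynomial-time algorithm distinguishes the following two cases for a $q$-uniform hypergraph on $N$ vertices.
\begin{itemize}
\item The hypergraph is 2-colorable.
\item Every independent set has fewer than $N/2^{(\log N)^{1-\eps}}$ vertices.
\end{itemize}
In particular, no such algorithm colors every 2-colorable $q$-uniform hypergraph with $2^{(\log N)^{1-\eps}}$ colors. The same holds for $q\ge6$ with ``4-colorable'' in place of ``2-colorable''.
\end{theorem}

The exponent $1-\eps$ cannot be replaced by $1$, since $N$ colors always suffice. A stronger assumption brings the bound closer still to a polynomial.

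\begin{theorem}\label{thm:subexp}
Suppose that, for some $\gamma>0$, 3SAT on $n$ variables has no $O(2^{n^\gamma})$-time algorithm. Then Theorem~\ref{thm:quasi} holds with $N^{1/(\log\log N)^{11}}$ in place of $2^{(\log N)^{1-\eps}}$.
\end{theorem}

This assumption follows from the Satisfiability Hypothesis, which is not affected by the recent refutation of ETH; see \cite{MIT26}.

Our proof resembles in outline the method that Guruswami, Lin, Ren, Sun, and Wu \cite{GLRSW24a,GLRSW24b} developed for parameterized inapproximability. That method has two stages.
\begin{itemize}
\item First, one reduces to a problem over vectors whose constraints are linear, apart from a nonlinear part of a very restricted shape.
\item Then, one encodes the solution by a Reed-Muller code with vector symbols, so that one test serves all coordinates. Linear constraints are checked by multiplying the codeword by an encoding of their coefficients.
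\end{itemize}
In \cite{GLRSW24b}, long vectors reduce the number of proof symbols. We use a large field to obtain error $2^{-t^{1-o(1)}}$ from symbols of $t^{1+o(1)}$ bits, while keeping every check linear.

\paragraph{Application Highlight: Covering Not-All-Equal Constraints}
The \emph{covering number} of a CSP is the least number of assignments such that each constraint is satisfied by one of them \cite{GHS02,DK13}. A hypergraph with chromatic number $\chi$, viewed as a system of not-all-equal constraints, has covering number $\lceil\log\chi\rceil\le\lceil\log N\rceil$. Theorem~\ref{thm:quasi} therefore shows that this trivial upper bound is nearly the best one can achieve.

\begin{corollary}
For every $\eps>0$, it is quasi-NP-hard to distinguish satisfiable instances of {\sc NAE-9SAT} on $N$ variables from instances with covering number at least $(\log N)^{1-\eps}$.
\end{corollary}

\paragraph{Paper Organization}
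Section~\ref{sec:overview} explains the ideas and their sources, and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:main} proves the main theorems from two ingredients. These are a reduction to paired linear equations (Section~\ref{sec:pairlin}) and a verifier for such equations (Section~\ref{sec:verifier}).

\section{Technical Overview}\label{sec:overview}

We want to exclude independent sets of density about $2^{-t}$ using about $2^t$ vertices. The reductions of \cite{KS17,Var15,Hua15} encode each label of a Label Cover instance by a quadratic code. Soundness $2^{-t}$ needs labels of $\Omega(t)$ bits, and their quadratic encodings have length $2^{\Omega(t^2)}$. So this route cannot give an exponent above $1/2$.

The Hadamard code is short enough, but it supports only linear checks. A linear system with perfect completeness is solved by Gaussian elimination, which is why \cite{KS14} has to give up exact colorability.

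\subsection{Isolating the Nonlinear Part}

An edge is properly colored as soon as \emph{one} of its parts is. Coloring can thus express a disjunction of two linear conditions. We arrange for this disjunction to be the only nonlinear feature of the instance.

Let $x$ be a satisfying assignment, and let $L$ map each low-degree polynomial $f$ to $f(x)$. For each Boolean polynomial $a$, either $a(x)=0$ or $a(x)=1$. Hence
\[
L(ag)=0\ \text{ for all }g\qquad\text{or}\qquad L((a+1)g)=0\ \text{ for all }g.
\]
Both alternatives are linear in $L$. Pairs of this kind appear in the inner tests of \cite{DG15,GHHSV17,KS17}. We impose them on the whole witness, before any local encoding.

If the formula is unsatisfiable, then for every linear $L$ that respects the clauses and has $L(1)=1$, the form $L(fg)$ has rank at least $t$. Degree $O(\log t)$ suffices for this. A random $a$ then satisfies each alternative with probability about $2^{-t}$. This rank gap is a version of the superposition soundness of \cite{KS17}, and was stated in terms of moment matrices by Guruswami, Ren, and Tang \cite{GRT26}. We include a short direct proof.

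\subsection{Checking All Coordinates at Once}

We hash each alternative to $t$ binary equations and regard them as one equation between vectors in $\F_2^t$. Identifying $\F_2^t$ with the field $\F_{2^t}$, we obtain a single equation $\langle c,y\rangle=1$. As in \cite{GLRSW24b}, we encode $y$ and $c$ by polynomials and check the equation on their product. We do so with the sum-check identities \cite{LFKN92,BFLS91}, read from a surface through the relevant points \cite{ALMSS98,DFKRS11}. The answer on a surface consists of few vectors, so its Hadamard encoding has length $2^{t^{1+o(1)}}$.

The verifier makes three queries. It reads a surface, one point of the sum-check tables for $c$, and one point of the encoding of $y$. The last table does not depend on $c$. It confines a cheating prover to one short list of vectors $y$, and such a list satisfies only a tiny fraction of the equations.

Finally, an edge takes three vertices from each of three Hadamard codes. In each code there is one base point and one shifted point for each alternative.

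\subsection{Future Works}

We do not obtain polynomial hardness $N^{\Omega(1)}$, and our reduction does not run in polynomial time. For 2-colorable hypergraphs with $q\le8$, we do not improve the earlier bounds. A two-query version of Theorem~\ref{thm:verifier} would lower the uniformity.

\section{Preliminaries}\label{sec:prelim}

Logarithms have base $2$, and $[m]=\{1,\dots,m\}$. Random choices are uniform unless stated otherwise. A set of vertices is \emph{independent} if it contains no edge. Its \emph{density} is the fraction of all vertices that it contains.

\subsection{Fourier Analysis}

Let $V$ be a finite vector space over $\F_2$, with dual $V^*$. Every $A\colon V^*\to\mathbb R$ can be written as
\[
A(X)=\sum_{\alpha\in V}\hat A(\alpha)(-1)^{X(\alpha)}.
\]
If $A$ is $0/1$-valued, then $\hat A(0)=\E A$ and $\sum_\alpha\hat A(\alpha)^2=\E A\le1$. For a subspace $R\subseteq V$, let $R^\perp\subseteq V^*$ be its annihilator. The average of $(-1)^{s(\alpha)}$ over $s\in R^\perp$ is $1$ if $\alpha\in R$, and $0$ otherwise.

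\begin{fact}\label{fct:holder}
Let $A$ be a nonnegative function on a finite set. Let $E_0A$ and $E_1A$ be obtained by averaging $A$ over the parts of two partitions. Then $\E[A\cdot E_0A\cdot E_1A]\ge(\E A)^3$.
\end{fact}
\begin{proof}
With the convention $0/0=0$, we have $\E[A/E_bA]\le1$ for $b\in\bin$. Apply H\"older's inequality to
$A=(A\cdot E_0A\cdot E_1A)^{1/3}(A/E_0A)^{1/3}(A/E_1A)^{1/3}$.
\end{proof}

\subsection{Reed-Muller Codes and Low Degree Testing}

Degree means total degree. By the Schwartz-Zippel lemma, a nonzero polynomial of degree $\Delta$ vanishes on at most a $\Delta/r$ fraction of a grid whose sides have size at least $r$. We index $y\in\F^{2^m}$ by $\bin^m$, and write $\tilde y$ for its multilinear extension.

We also use the list-decoding form of the line-versus-point test.

\begin{theorem}[Arora and Sudan \cite{AS03}]\label{thm:ldt}
There is an absolute constant $C\ge1$ with the following property. Let $m,\Delta\ge1$ and $\delta\in(0,1)$, and let $\F$ be a finite field with $|\F|\ge(2m\Delta/\delta)^C$. For every $f\colon\F^m\to\F$ there is a list $\Lc$ of at most $(2/\delta)^C$ polynomials of degree at most $\Delta$ such that, for every family $(P_{u,v})_{u,v\in\F^m}$ of univariate polynomials of degree at most $\Delta$,
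\[
\Pr_{u,v\in\F^m,\ \sigma\in\F}\Big[P_{u,v}(\sigma)=f(u+\sigma v)\ \text{ and }\ f(u+\sigma v)\ne\Psi(u+\sigma v)\text{ for all }\Psi\in\Lc\Big]\le\delta .
\]
\end{theorem}

In \cite{AS03}, the list consists of all polynomials that agree with $f$ on a $\mathrm{poly}(\delta)$ fraction of the points. It thus depends only on $f$, and the Johnson bound limits its size. Our version with parametrized lines follows by choosing a random parametrization of each line. The event $v=0$ is absorbed by enlarging $C$.

\section{Proof of the Main Theorems}\label{sec:main}

Let $\varphi$ be a 3CNF formula with $n\ge2$ variables, and let $t\ge2$ be an integer. From now on,
\begin{equation}\label{eq:params}
j=\lceil\log t\rceil,\qquad m=\lceil 6j\log(n+1)\rceil,\qquad Q=2^t,\qquad \F=\F_Q .
\end{equation}
We assume that $t\ge C_0m^2$, where $C_0$ is a sufficiently large absolute constant. Both main theorems follow from the next statement.

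\begin{theorem}\label{thm:main}
Given $\varphi$ and $t$, one can deterministically construct a 9-uniform hypergraph $\Hc_9$ and a 6-uniform hypergraph $\Hc_6$ in time $Q^{O(m^4)}$. Each has between $Q$ and $Q^{O(m^4)}$ vertices, and the following hold.
\begin{itemize}
\item If $\varphi$ is satisfiable, then $\Hc_9$ is 2-colorable and $\Hc_6$ is 4-colorable.
\item Otherwise, every independent set in either hypergraph has density at most $Q^{-\Omega(1/m)}$.
\end{itemize}
\end{theorem}

\subsection{Reduction from 3SAT to \PL}

\begin{definition}[\PL]
A \PL{} instance consists of vectors $c_{\kappa,b}\in\F^{2^m}$, for $\kappa\in\F^3$ and $b\in\bin$.
\begin{itemize}
\item It is a \emph{yes-instance} if there is $y\in\F^{2^m}$ such that, for every $\kappa$, we have $\langle c_{\kappa,0},y\rangle=1$ or $\langle c_{\kappa,1},y\rangle=1$.
\item It is a \emph{no-instance} if $\Pr_\kappa[\langle c_{\kappa,b},y\rangle=1]\le Q^{-1/2}$ for every $y\in\F^{2^m}$ and $b\in\bin$.
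\end{itemize}
\end{definition}

\begin{theorem}\label{thm:pairlin}
In time $Q^{O(1)}$, one can map $\varphi$ to a \PL{} instance. It is a yes-instance if $\varphi$ is satisfiable, and a no-instance otherwise.
\end{theorem}

We prove Theorem~\ref{thm:pairlin} in Section~\ref{sec:pairlin}.

\subsection{A Three-Query Linear Verifier for \PL}

\begin{definition}[Linear Verifier]\label{def:verifier}
A \emph{linear verifier} consists of the following data.
\begin{itemize}
\item A set $W$ of \emph{blocks}, an $\F_2$-space $V$ of \emph{labels}, and a linear map $e\colon V\to\F_2$.
\item For each $w\in W$, two subspaces $H_{w,0},H_{w,1}\subseteq V$.
\item A set of \emph{probes}. A probe $\pi$ has a block $w(\pi)$, an index $\kappa(\pi)\in\F^3$, and a point $p(\pi)\in\F^m$. It also has surjective $\F_2$-linear maps $\loc_\pi\colon V\to\F^{2m+1}$ and $\glob_\pi\colon V\to\F$. All blocks have the same number of probes.
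\end{itemize}
A \emph{proof} consists of labels $(\alpha_w)_{w\in W}$ and two tables $\Phi\colon\F^3\times\F^m\to\F^{2m+1}$ and $G\colon\F^m\to\F$. A probe $\pi$ with block $w$, index $\kappa$, and point $p$ \emph{$b$-accepts} the proof if
\[
e(\alpha_w)=1,\qquad \alpha_w\in H_{w,b},\qquad \loc_\pi(\alpha_w)=\Phi(\kappa,p),\qquad \glob_\pi(\alpha_w)=G(p).
\]
\end{definition}

\begin{theorem}\label{thm:verifier}
From a \PL{} instance one can construct a linear verifier in time $Q^{O(m^4)}$. It has $Q^{O(m)}$ probes and $Q^{O(m^4)}$ labels, and the following hold.
\begin{itemize}
\item For a yes-instance, there is a proof that every probe $0$-accepts or $1$-accepts.
\item For a no-instance, every proof, and each $b\in\bin$, a random probe $b$-accepts with probability at most $\eta=Q^{-c_0/m}$. Here $c_0\in(0,1)$ is an absolute constant.
\end{itemize}
\end{theorem}

We prove Theorem~\ref{thm:verifier} in Section~\ref{sec:verifier}.

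\subsection{Reduction from the Verifier to Hypergraph Coloring}

Fix the verifier obtained from $\varphi$ by Theorems~\ref{thm:pairlin} and~\ref{thm:verifier}. We generate edges by the following experiment.
\begin{enumerate}[label=\textbf{(E\arabic*)}]
\item Draw a probe $\pi_1$. Then, independently, draw a probe $\pi_2$ with the same index and point as $\pi_1$, and a probe $\pi_3$ with the same point as $\pi_1$. Write $w_i=w(\pi_i)$.
\item For $b\in\bin$, let $R_b$ be the subspace of all $\alpha=(\alpha_1,\alpha_2,\alpha_3)\in V^3$ such that
\[
\alpha_1\in H_{w_1,b},\qquad \loc_{\pi_1}(\alpha_1)=\loc_{\pi_2}(\alpha_2),\qquad \glob_{\pi_1}(\alpha_1)=\glob_{\pi_3}(\alpha_3).
\]
Identify the dual of $V^3$ with $(V^*)^3$, and put $\mathbf e=(e,0,0)\in(V^*)^3$.
\item Independently draw $X,X'\in(V^*)^3$, $s^0\in\mathbf e+R_0^\perp$, and $s^1\in\mathbf e+R_1^\perp$.
\end{enumerate}
The vertex set of $\Hc_9$ is $W\times V^*$. An outcome of the experiment lists the nine vertices
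\[
(w_i,X_i),\qquad (w_i,X_i+s^0_i),\qquad (w_i,X_i+s^1_i)\qquad\qquad(i=1,2,3).
\]
The vertex set of $\Hc_6$ is $W\times V^*\times V^*$. An outcome lists the six vertices
\[
(w_i,X_i,X'_i),\qquad (w_i,X_i+s^0_i,X'_i+s^1_i)\qquad\qquad(i=1,2,3).
\]
In each hypergraph, the edges are the possible lists that have no repeated vertex.

\begin{lemma}[Parameters]\label{lem:params}
Both hypergraphs have between $Q$ and $Q^{O(m^4)}$ vertices and can be built in time $Q^{O(m^4)}$. In either one, the random list repeats a vertex with probability at most $36/Q$.
\end{lemma}
\begin{proof}
We have $|V|\ge Q$ because $\glob_\pi$ is surjective. The experiment has $Q^{O(m^4)}$ outcomes, and we enumerate them.

Two listed vertices with different $i$ coincide with probability at most $1/|V|$. Indeed, $X_1,X_2,X_3$ are uniform and independent of each other and of the shifts.

Next, $R_b^\perp$ contains $(u\circ\loc_{\pi_1},u\circ\loc_{\pi_2},0)$ and $(u'\circ\glob_{\pi_1},0,u'\circ\glob_{\pi_3})$ for all $\F_2$-linear functionals $u,u'$. By surjectivity, each of the three projections of $R_b^\perp$ has at least $Q$ elements. So $s^b_i$ takes any given value with probability at most $1/Q$. Hence two listed vertices with the same $i$ also coincide with probability at most $1/Q$. There are at most $\binom92=36$ pairs.
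\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
If $\varphi$ is satisfiable, then $\Hc_9$ is 2-colorable and $\Hc_6$ is 4-colorable.
\end{lemma}
\begin{proof}
Take the proof given by Theorem~\ref{thm:verifier}. Color $(w,Y)$ by $Y(\alpha_w)$, and color $(w,Y,Y')$ by $(Y(\alpha_w),Y'(\alpha_w))$.

Fix an outcome, and choose $b$ such that $\pi_1$ $b$-accepts. All three probes accept for some choice of the bit, so they agree with the tables $\Phi$ and $G$. It follows that $(\alpha_{w_1},\alpha_{w_2},\alpha_{w_3})\in R_b$. Therefore
\[
\sum_{i=1}^3s^b_i(\alpha_{w_i})=e(\alpha_{w_1})=1 .
\]
For some $i$, adding $s_i^b$ thus changes the color. So neither list is monochromatic.
\end{proof}

The next lemma restates the soundness of the verifier in the form needed for Fourier analysis.

\begin{lemma}\label{lem:odd}
Suppose that $\varphi$ is unsatisfiable. For each $w\in W$, let $r_w\colon V\to[0,1]$ satisfy $\sum_\alpha r_w(\alpha)\le1$. Then, for $b\in\bin$,
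\[
\E_{\pi_1,\pi_2,\pi_3}\ \sum_{\alpha\in R_b:\ e(\alpha_1)=1}r_{w_1}(\alpha_1)\,r_{w_2}(\alpha_2)\,r_{w_3}(\alpha_3)\le\eta .
\]
\end{lemma}
\begin{proof}
Increasing $r_w(0)$ if necessary, we may assume that each $r_w$ is a probability distribution. Build a random proof by the following independent choices.
\begin{itemize}
\item For each $w$, draw $\alpha_w$ from $r_w$.
\item For each $(\kappa,p)$, draw a probe $\pi$ with this index and point, and a fresh label $\alpha$ from $r_{w(\pi)}$. Set $\Phi(\kappa,p)=\loc_\pi(\alpha)$.
\item For each $p$, draw a probe $\pi$ with this point, and a fresh label $\alpha$ from $r_{w(\pi)}$. Set $G(p)=\glob_\pi(\alpha)$.
\end{itemize}
Entries that no probe reads are arbitrary. The left side of the claim is exactly the probability that a random probe $b$-accepts this random proof. Now apply Theorem~\ref{thm:verifier}.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
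If $\varphi$ is unsatisfiable, every independent set of $\Hc_9$ or $\Hc_6$ has density at most $\eta^{1/20}$.
\end{lemma}
\begin{proof}
Let $I$ be an independent set of density $\theta$. Let $A_w$ be the indicator function of $I$ on the vertices of block $w$, and put $\mu_w=\E A_w$.

We first show that $I$ is often dense in the three blocks together. For a random probe $\pi$, let $\nu(\kappa,p)$ be the expectation of $\mu_{w(\pi)}$ given its index and point. Let $\nu(p)$ be the expectation given only its point. Since $w(\pi)$ is uniform, $\E\nu(p)=\theta$. Two applications of Jensen's inequality give
\begin{equation}\label{eq:dense}
\E[\mu_{w_1}\mu_{w_2}\mu_{w_3}]=\E[\nu(\kappa,p)^2\,\nu(p)]\ge\E[\nu(p)^3]\ge\theta^3 .
\end{equation}

\paragraph{The Hypergraph $\Hc_9$}
Fix the three probes and put $A(X)=\prod_iA_{w_i}(X_i)$. Then $\hat A(\alpha)=\prod_i\hat A_{w_i}(\alpha_i)$. Let $T_bA(X)$ be the average of $A$ over $X+\mathbf e+R_b^\perp$. Let $E_bA(X)$ be its average over $X+\mathrm{span}(\mathbf e)+R_b^\perp$. Both functions take values in $[0,1]$, and
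\[
T_bA(X)=\sum_{\alpha\in R_b}(-1)^{e(\alpha_1)}\hat A(\alpha)(-1)^{X(\alpha)},\qquad
E_bA(X)=\sum_{\alpha\in R_b:\ e(\alpha_1)=0}\hat A(\alpha)(-1)^{X(\alpha)} .
\]
By Parseval's identity,
\[
O_b:=\E_X\big[(T_bA-E_bA)^2\big]=\sum_{\alpha\in R_b:\ e(\alpha_1)=1}\hat A(\alpha)^2 .
\]
Given the probes, all nine vertices lie in $I$ with probability
\begin{align*}
\E_X[A\cdot T_0A\cdot T_1A]
&\ge\E_X[A\cdot E_0A\cdot E_1A]-\sqrt{O_0}-\sqrt{O_1}\\
&\ge(\mu_{w_1}\mu_{w_2}\mu_{w_3})^3-\sqrt{O_0}-\sqrt{O_1}.
\end{align*}
The first step uses Cauchy-Schwarz, and the second uses Fact~\ref{fct:holder}.

Now average over the probes. Lemma~\ref{lem:odd} with $r_w=\hat A_w^2$ gives $\E O_b\le\eta$. By \eqref{eq:dense} and Jensen's inequality, the list lies in $I$ with probability at least $\theta^9-2\sqrt\eta$. Since $I$ is independent, every such list repeats a vertex. Lemma~\ref{lem:params} yields
\[
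\theta^9\le2\sqrt\eta+36/Q .
\]

\paragraph{The Hypergraph $\Hc_6$}
Here $A_w$ has Fourier coefficients $\hat A_w(\alpha,\alpha')$ with $\alpha,\alpha'\in V$. Given the probes, all six vertices lie in $I$ with probability
\[
\sum_{\alpha\in R_0,\ \alpha'\in R_1}(-1)^{e(\alpha_1)+e(\alpha'_1)}\prod_{i=1}^3\hat A_{w_i}(\alpha_i,\alpha'_i)^2 .
\]
The term $\alpha=\alpha'=0$ equals $(\mu_{w_1}\mu_{w_2}\mu_{w_3})^2$. A negative term has $e(\alpha_1)=1$ or $e(\alpha_1')=1$. The terms of the first kind have expected total weight at most $\eta$, by Lemma~\ref{lem:odd} with $b=0$ and $r_w(\alpha)=\sum_{\alpha'}\hat A_w(\alpha,\alpha')^2$. The second kind is symmetric. As before, we obtain
\[
\theta^6\le2\eta+36/Q .
\]

In both cases $\theta^9\le38\sqrt\eta$, since $1/Q\le\eta\le1$. For large $C_0$ we have $\eta\le38^{-20}$, and so $\theta\le\eta^{1/20}$.
\end{proof}

\subsection{Putting Everything Together}

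Lemmas~\ref{lem:params}, \ref{lem:complete}, and~\ref{lem:sound} prove Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorems~\ref{thm:quasi} and~\ref{thm:subexp}]
Let $N$ be the number of vertices of $\Hc_9$ or $\Hc_6$, and let $n$ be large. We have $t\le\log N\le O(m^4t)$. So in the unsatisfiable case, every independent set has density at most
\begin{equation}\label{eq:final}
2^{-\Omega(t/m)}\le2^{-\Omega((\log N)/m^5)} .
\end{equation}

For Theorem~\ref{thm:quasi}, take $t=\lceil\log n\rceil^B$ for an integer $B\ge\max\{5,11/\eps\}$. Then $m=O(\log n\log\log n)\le\log^2n$, so $t\ge C_0m^2$. Also $m^5=o(t^{\eps})=o((\log N)^\eps)$. Hence \eqref{eq:final} is less than $2^{-(\log N)^{1-\eps}}$. The reduction takes time $2^{(\log n)^{O(1)}}$.

For Theorem~\ref{thm:subexp}, take $t=\lceil n^{\gamma/2}\rceil$. Then $m=O(\log^2n)$, so $t\ge C_0m^2$. Moreover $\log\log N\ge(\gamma/2)\log n$, and thus $m^5=O((\log\log N)^{10})$. Hence \eqref{eq:final} is less than $N^{-1/(\log\log N)^{11}}$. The reduction, followed by any polynomial-time algorithm, takes time $2^{O(m^4t)}\le2^{n^\gamma}$.

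For larger $q$, take as edges all $q$-sets that contain an edge. A proper coloring stays proper. An independent set of the new hypergraph with at least $q$ vertices is independent in the old one. Finally, a proper coloring with $k$ colors has an independent class of density at least $1/k$. This gives the statements about coloring.
\end{proof}

\section{From 3SAT to \PL}\label{sec:pairlin}

This section proves Theorem~\ref{thm:pairlin}. Let $P_d$ be the space of functions $\F_2^n\to\F_2$ of degree at most $d$, with $P_d=\{0\}$ for $d<0$. For a clause $K$ of $\varphi$, let $f_K\in P_3$ be the indicator that $K$ is violated. Call an $\F_2$-linear map $L$ from $P_d$ to $\F_2$ or $\F$ \emph{admissible} if
\[
L(f_Kg)=0\qquad\text{for every clause $K$ and every }g\in P_{d-3}.
\]
Evaluation at a satisfying assignment is admissible.

\subsection{The Rank Gap}

\begin{lemma}\label{lem:rank}
Let $\varphi$ be unsatisfiable and let $h\ge0$ be an integer. If $L\colon P_{6h}\to\F_2$ is admissible and $L(1)=1$, then the bilinear form $(f,g)\mapsto L(fg)$ on $P_{3h}$ has rank at least $2^h$.
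\end{lemma}
\begin{proof}
We use induction on $h$. The case $h=0$ holds because $L(1)=1$. Let $h\ge1$, and define $z\in\F_2^n$ by $z_i=L(x_i)$.

Suppose that $L((x_i+z_i)g)=0$ for all $i$ and all $g\in P_2$. Removing one variable at a time from a monomial shows that $L(f)=f(z)$ for all $f\in P_3$. Then $f_K(z)=L(f_K)=0$ for every clause, which is impossible. So there are $i$ and $g\in P_2$ with $L((x_i+z_i)g)=1$. Put
\[
\omega_0=(x_i+z_i)g,\qquad \omega_1=x_i+z_i+1 .
\]
Both functions lie in $P_3$. They satisfy $\omega_b^2=\omega_b$, $\omega_0\omega_1=0$, and $L(\omega_0)=L(\omega_1)=1$.

Define $L_b\colon P_{6h-6}\to\F_2$ by $L_b(f)=L(\omega_bf)$. This map is admissible and $L_b(1)=1$. For $f,f'\in P_{3h-3}$, the functions $\omega_bf$ and $\omega_{b'}f'$ lie in $P_{3h}$, and
\[
L(\omega_bf\cdot\omega_{b'}f')=\begin{cases}L_b(ff')&b=b',\\0&b\ne b'.\end{cases}
\]
The Gram matrix of these functions is block diagonal with two blocks. By induction, each block has rank at least $2^{h-1}$.
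\end{proof}

\subsection{Packing the Equations into Vectors}

Let $g_1,\dots,g_D$ be the monomial basis of $P_{3j}$. By \eqref{eq:params}, $D\le\dim P_{6j}\le(n+1)^{6j}\le2^m$. Let $\mathrm{Tr}\colon\F\to\F_2$ be the trace. We use the small-bias family of \cite{AGHP92}:
\[
a_{\lambda,\zeta}=\sum_{i=1}^D\mathrm{Tr}(\lambda\zeta^i)\,g_i\in P_{3j}\qquad(\lambda,\zeta\in\F).
\]

\begin{fact}\label{fct:bias}
If $T$ is an $\F_2$-linear map of rank $r$ on $P_{3j}$, then $T(a_{\lambda,\zeta})$ takes any given value with probability at most $2^{-r}+D/Q$.
\end{fact}
\begin{proof}
For a nonzero functional $\ell$ on $P_{3j}$, we have $\ell(a_{\lambda,\zeta})=\mathrm{Tr}(\lambda\sum_i\ell(g_i)\zeta^i)$. This bit is uniform unless $\zeta$ is one of the at most $D$ roots of the sum. So its bias is at most $D/Q$. Apply Fourier inversion on the image of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairlin}]
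The admissible maps $P_{6j}\to\F_2$ form a vector space. Compute a basis by Gaussian elimination, and pad it with zeros to a list $(L_z)_{z\in\bin^m}$. For $y\in\F^{2^m}$, the map $L_y=\sum_zy_zL_z$ is admissible with values in $\F$.

For $\kappa=(\lambda,\zeta,\beta)$ and $b\in\bin$, define $c_{\kappa,b}$ by requiring, for all $y$, that
\begin{equation}\label{eq:c}
\langle c_{\kappa,b},y\rangle=L_y(1)+\sum_{i=1}^D\beta^i\,L_y\big((a_{\lambda,\zeta}+b)g_i\big).
\end{equation}
The right side is $\F$-linear in $y$, so this is well defined. Since $2^m\le Q$, the construction takes time $Q^{O(1)}$.

\paragraph{Completeness}
Let $x$ satisfy $\varphi$, and choose $y$ so that $L_y$ is evaluation at $x$. Given $\kappa$, take $b=a_{\lambda,\zeta}(x)$. Every term of the sum in \eqref{eq:c} vanishes, and $\langle c_{\kappa,b},y\rangle=1$.

\paragraph{Soundness}
Let $\varphi$ be unsatisfiable, and fix $y$ and $b$. For fixed $(\lambda,\zeta)$, the expression \eqref{eq:c} is a polynomial in $\beta$ of degree at most $D$. It equals $1$ with probability at most $D/Q$, unless
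\begin{equation}\label{eq:kernel}
L_y(1)=1\qquad\text{and}\qquad L_y\big((a_{\lambda,\zeta}+b)g_i\big)=0\ \text{ for all }i\in[D].
\end{equation}
To bound the probability of \eqref{eq:kernel}, we may assume that $L_y(1)=1$. Choose an $\F_2$-linear $\psi\colon\F\to\F_2$ with $\psi(1)=1$, and put $L=\psi\circ L_y$. Then $L$ is admissible and $L(1)=1$.

By Lemma~\ref{lem:rank}, the map $T(a)=(L(ag_i))_{i\in[D]}$ on $P_{3j}$ has rank at least $2^j\ge t$. Condition \eqref{eq:kernel} implies $T(a_{\lambda,\zeta})=T(b)$, where $b$ is viewed as a constant function. By Fact~\ref{fct:bias}, this has probability at most $(1+D)/Q$. In total,
\[
\Pr_\kappa[\langle c_{\kappa,b},y\rangle=1]\le(2D+1)/Q\le Q^{-1/2}.\qedhere
\]
\end{proof}

\section{The Linear Verifier}\label{sec:verifier}

This section proves Theorem~\ref{thm:verifier}.

\subsection{The Identities}

For $\rho\in\F^m$, $i\in[m]$, and $s\in\bin$, let $\rho^{i,s}$ be $\rho$ with its $i$-th coordinate replaced by $s$. Given $c\in\F^{2^m}$ and a bit $e$, consider the following identities for polynomials $\Psi_0,\dots,\Psi_m$ on $\F^m$:
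\begin{equation}\label{eq:sumcheck}
\begin{aligned}
\Psi_1(\rho)&=\tilde c(\rho^{1,0})\,\Psi_0(\rho^{1,0})+\tilde c(\rho^{1,1})\,\Psi_0(\rho^{1,1}),\\
\Psi_i(\rho)&=\Psi_{i-1}(\rho^{i,0})+\Psi_{i-1}(\rho^{i,1})\qquad(2\le i\le m),\\
\Psi_m(\rho)&=e .
\end{aligned}
\end{equation}

\begin{fact}\label{fct:sumcheck}
Let $e=1$.
\begin{enumerate}[label=(\alph*)]
\item Given $y$, put $\Psi_0=\tilde y$ and $\Psi_i(p)=\sum_{z\in\bin^i}(\tilde c\,\tilde y)(z,p_{i+1},\dots,p_m)$ for $i\in[m]$. These polynomials have degree at most $2m$. If $\langle c,y\rangle=1$, they satisfy \eqref{eq:sumcheck} for all $\rho$.
\item Let $\Psi_0,\dots,\Psi_m$ have degree at most $2m$, and let $y$ be the restriction of $\Psi_0$ to $\bin^m$. If $\langle c,y\rangle\ne1$, then \eqref{eq:sumcheck} holds for at most a $3m/Q$ fraction of all $\rho$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (a) follows by substitution. For (b), suppose that all identities held for every $\rho$. Expanding them from the last to the first would give $1=\sum_{z\in\bin^m}\tilde c(z)\Psi_0(z)=\langle c,y\rangle$. So one identity fails somewhere. The difference of its two sides is a nonzero polynomial in $\rho$ of degree at most $3m$.
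\end{proof}

\subsection{The Construction}

Fix distinct $\tau_0,\dots,\tau_{2m}\in\F$, and put $Z(\tau)=\prod_{h=0}^{2m}(\tau-\tau_h)$.

\paragraph{Blocks}
A block is a tuple $w=(\kappa,\rho,\xi,v)$ with $\kappa\in\F^3$ and $\rho,\xi,v\in\F^m$. Let $\Gamma_\rho\colon\F\to\F^m$ be the curve of degree at most $2m$ with $\Gamma_\rho(\tau_0)=\rho$ and $\Gamma_\rho(\tau_{2i-1+s})=\rho^{i,s}$ for all $i,s$. The \emph{surface} of $w$ is
\[
S_w(\tau,\sigma)=\Gamma_\rho(\tau)+Z(\tau)\,\xi+\sigma v .
\]

\paragraph{Labels}
A label $\alpha$ consists of a bit $e(\alpha)$ and $2m+1$ polynomials in $\F[\tau,\sigma]$, named $F_0$ and $F_{b,i}$ for $b\in\bin$ and $i\in[m]$. Each has degree at most $2m(2m+1)$, and degree at most $2m$ in $\sigma$. Thus $|V|=Q^{O(m^4)}$. If $\Psi$ has degree at most $2m$, then $\Psi\circ S_w$ meets both degree bounds.

\paragraph{Subspaces}
The label $\alpha$ lies in $H_{w,b}$ if it satisfies \eqref{eq:sumcheck} at the point $\rho$ of $w$, with $c=c_{\kappa,b}$ and $e=e(\alpha)$. Here $F_0$ stands for $\Psi_0$ and $F_{b,i}$ stands for $\Psi_i$. Values at $\rho$ are read at $(\tau_0,0)$, and values at $\rho^{i,s}$ are read at $(\tau_{2i-1+s},0)$. These conditions are homogeneous and $\F_2$-linear in $\alpha$.

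\paragraph{Probes}
A probe is a triple $\pi=(w,\tau,\sigma)$ with $\tau,\sigma\in\F$ and $Z(\tau)\ne0$. Its index is the $\kappa$ of $w$, and its point is $S_w(\tau,\sigma)$. The map $\loc_\pi$ evaluates all $2m+1$ polynomials at $(\tau,\sigma)$. The map $\glob_\pi$ evaluates only $F_0$ there. Both are surjective, since the polynomials may be constants.

\medskip
There are $Q^{O(m)}$ probes, equally many for each block. All of this data can be computed in time $Q^{O(m^4)}$.

\subsection{The Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:verifier}]
\textbf{Completeness.}
Let $y$ witness a yes-instance. For each $\kappa$ and $b$, let $\Psi_{\kappa,b,1},\dots,\Psi_{\kappa,b,m}$ be the polynomials of Fact~\ref{fct:sumcheck}(a) for $c_{\kappa,b}$ and $y$. Put $G=\tilde y$, and let $\Phi(\kappa,p)$ list the values $\tilde y(p)$ and $\Psi_{\kappa,b,i}(p)$. Give block $w$ the label with
\[
e=1,\qquad F_0=\tilde y\circ S_w,\qquad F_{b,i}=\Psi_{\kappa,b,i}\circ S_w .
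\]
Every probe agrees with both tables. By Fact~\ref{fct:sumcheck}(a), the label lies in $H_{w,b}$ whenever $\langle c_{\kappa,b},y\rangle=1$. This holds for at least one $b$.

\paragraph{Soundness}
Fix a no-instance, a proof, and a bit $b$. For a block $w$, write $F^w_0,F^w_1,\dots,F^w_m$ for the polynomials $F_0,F_{b,1},\dots,F_{b,m}$ of $\alpha_w$. Put $f_{\kappa,0}=G$. For $i\in[m]$, let $f_{\kappa,i}$ be the coordinate of $\Phi(\kappa,\cdot)$ that corresponds to $F_{b,i}$.

Let $C$ be the constant of Theorem~\ref{thm:ldt}, and set
\[
\delta=2\,Q^{-1/(4C(m+1))},\qquad \Lambda=(2/\delta)^C=Q^{1/(4(m+1))}.
\]
Since $t\ge C_0m^2$, we have $\delta<1$ and $(4m^2/\delta)^C=(2m^2)^C\Lambda\le Q$. So Theorem~\ref{thm:ldt} applies with $\Delta=2m$. It gives a list $\Lc_{\kappa,i}$ of size at most $\Lambda$ for each $f_{\kappa,i}$. We take the same list $\Lc_{\kappa,0}=\Lc_0$ for all $\kappa$, as $G$ does not depend on $\kappa$.

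For a random probe $(w,\tau,\sigma)$ with point $p$, consider four events.
\begin{enumerate}[label=\textbf{(B\arabic*)}]
\item For some $i$, we have $F_i^w(\tau,\sigma)=f_{\kappa,i}(p)$, but no $\Psi\in\Lc_{\kappa,i}$ takes this value at $p$.

Fix $\kappa,\rho,\tau$, and put $u=\Gamma_\rho(\tau)+Z(\tau)\xi$. Since $Z(\tau)\ne0$, the map $(\xi,v)\mapsto(u,v)$ is a bijection. Moreover $p=u+\sigma v$. Apply Theorem~\ref{thm:ldt} to $P_{u,v}=F_i^w(\tau,\cdot)$ for each $i$. The event has probability at most $(m+1)\delta$.

\item For some $i$ and some $\Psi\in\Lc_{\kappa,i}$, the polynomials $F_i^w$ and $\Psi\circ S_w$ are distinct but agree at $(\tau,\sigma)$.

Fix $w$. Both polynomials have degree at most $6m^2$, and $(\tau,\sigma)$ ranges over a grid with sides of size at least $Q/2$. The event has probability at most $12m^2(m+1)\Lambda/Q$.

\item Some $\Psi_0\in\Lc_0$ restricts on $\bin^m$ to a vector $y$ with $\langle c_{\kappa,b},y\rangle=1$.

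The list $\Lc_0$ is fixed and $\kappa$ is uniform. By the definition of a no-instance, the event has probability at most $\Lambda Q^{-1/2}\le Q^{-1/4}$.

\item Event (B3) fails, but some tuple in $\Lc_{\kappa,0}\times\dots\times\Lc_{\kappa,m}$ satisfies \eqref{eq:sumcheck} at $\rho$, with $c=c_{\kappa,b}$ and $e=1$.

Fix $\kappa$. There are at most $\Lambda^{m+1}=Q^{1/4}$ tuples, and $\rho$ is uniform. By Fact~\ref{fct:sumcheck}(b), the event has probability at most $3mQ^{-3/4}$.
\end{enumerate}

Suppose that the probe $b$-accepts, and that neither (B1) nor (B2) occurs. Then for each $i$ there is $\Psi_i\in\Lc_{\kappa,i}$ with $F_i^w=\Psi_i\circ S_w$. Since $\alpha_w\in H_{w,b}$ and $e(\alpha_w)=1$, this tuple satisfies \eqref{eq:sumcheck} at $\rho$ with $e=1$. So (B3) or (B4) occurs.

The probability of $b$-acceptance is therefore at most
\[
(m+1)\delta+\frac{12m^2(m+1)\Lambda}{Q}+Q^{-1/4}+3mQ^{-3/4}.
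\]
We have $\delta\le2Q^{-1/(8Cm)}$ and $Q^{1/m}\ge2^{C_0m}$. For large $C_0$, each of the four terms is at most $\frac14Q^{-1/(16Cm)}$. The theorem follows with $c_0=1/(16C)$.
\end{proof}

\end{document}
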